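\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{exa}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\NC}{{\mathrm{NC}}}
\newcommand{\Br}{{\mathrm{Br}}}
\newcommand{\Min}{{\mathrm{Min}}}
\newcommand{\rk}{{\mathsf{rk}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\T}{{\mathcal{T}}}
\newcommand{\hK}{{\widehat{K}}}

\title[Noncrossing Chains and CAT(0) Braid Groups]{On the Curvature of Noncrossing Chains and\\ the CAT(0) Problem for Braid Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brady and McCammond built a piecewise Euclidean complex from the maximal chains in the lattice of noncrossing partitions of $\{1,\dots,n\}$. They conjectured that it is CAT(0), and showed that this would make the $n$-strand braid group a CAT(0) group. We prove the converse for every $n$: if the braid group acts properly and cocompactly on any CAT(0) space, of any dimension, then their complex is CAT(0). Hence their conjecture is equivalent to a positive answer to Charney's question on braid groups, and that question is decidable for each $n$. The proof is a rigidity theorem. In every geometric action of the central quotient on a CAT(0) space, the translation lengths of multitwists obey one explicit formula up to scale, the angles at infinity between multitwists are the same, and the complex of noncrossing chains embeds isometrically in the boundary.
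\end{abstract}

\maketitle

\section{Introduction}
The lattice $\NC_n$ of noncrossing partitions of $[n]=\{1,\dots,n\}$ has $n^{n-2}$ maximal chains. Stanley \cite{Stanley} matched them with parking functions, and Cheng, Eu, Fu and Yao \cite{CEFY} found bijections, in types $A$ and $B$, that also record the Bruhat order along a chain. The same chains index the top cells of Brady's classifying space \cite{Brady01} for the braid group $\Br_n$. Brady and McCammond \cite{BM} gave these cells a Euclidean shape and conjectured that the result is nonpositively curved. This would answer Charney's question \cite{Charney} of whether braid groups are CAT(0). The conjecture prescribes one complex and one metric, while the question allows an arbitrary space. We show that the two problems are nevertheless equivalent for each $n$ (Theorem \ref{thm:main}), because every space that answers the question contains the complex of noncrossing chains at infinity (Theorem \ref{thm:rigid}).

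\subsection{The orthoscheme complex}
An isometric group action is \emph{geometric} if it is proper and cocompact. A \emph{model} of a group is a proper CAT(0) space on which it acts geometrically, and a \emph{CAT(0) group} is a group with a model. Our reference for these notions is \cite{BH}.

Let $P$ be a finite bounded graded poset of rank $N$. Its \emph{orthoscheme complex} $|P|$ is the order complex of $P$ in which each maximal chain $w_0<\cdots<w_N$ is a copy of the Euclidean simplex $1\ge u_1\ge\cdots\ge u_N\ge 0$. The element $w_i$ is the vertex with exactly $i$ coordinates equal to $1$. The link of the edge $w_0w_N$ is a piecewise spherical complex $L(P)$, called the \emph{diagonal link}.

\begin{thm}[{Brady--McCammond \cite[Section 8]{BM}}] \label{thm:BM}
If $|\NC_n|$ is CAT(0), then the orthoscheme metric on Brady's classifying space is nonpositively curved, and $\Br_n$ is a CAT(0) group.
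\end{thm}

The \emph{Brady--McCammond conjecture} \cite[Conjecture 8.4]{BM} asserts that $|\NC_n|$ is CAT(0) for all $n$. It was proved for $n=4$ by Brady \cite{Brady00}, for $n=5$ in \cite{BM}, for $n=6$ by Haettel, Kielak and Schwer \cite{HKS}, and for $n=7$ by Jeong \cite{Jeong}; see \cite{PV} for a recent account. Neither problem has a positive answer for all Artin groups. The analogous complexes of types $D_4$, $F_4$ and $H_4$ are not CAT(0) \cite{BM}, and a recent preprint \cite{OpenAI} constructs an Artin group on 116 generators that is not a CAT(0) group.

\subsection{The converse}
Our main result is the following.

\begin{thm} \label{thm:main}
For every $n\ge 3$, the braid group $\Br_n$ is a CAT(0) group if and only if $|\NC_n|$ is a CAT(0) space.
\end{thm}

\begin{cor} \label{cor:main} The following statements hold.
\begin{enumerate}
\item If $\Br_n$ is a CAT(0) group, then it is the fundamental group of a compact, nonpositively curved, piecewise Euclidean complex of dimension $n-1$.
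\item There is an algorithm that decides, given $n$, whether $\Br_n$ is a CAT(0) group.
\item If the Brady--McCammond conjecture holds, then all Artin groups of types $A$ and $B$ are CAT(0). If it fails, then only finitely many of them are.
\end{enumerate}
\end{cor}

\subsection{Rigidity of Dehn twists}
Let $D_n$ be a disc with $n$ punctures, placed in order at the vertices of a convex polygon. We regard $\Br_n$ as its mapping class group, and write $G_n$ for the quotient of $\Br_n$ by the boundary twist. A \emph{curve} $\alpha$ is an isotopy class of simple closed curves enclosing $k(\alpha)$ punctures, where $2\le k(\alpha)\le n-1$. Its Dehn twist is $T_\alpha$. A \emph{multicurve} is a set of pairwise disjoint curves, and a \emph{multitwist} is a product of powers of the twists about the curves of a multicurve.

A \emph{weighted multicurve} is a real linear combination $x=\sum x_\alpha\alpha$ supported on a multicurve. Define
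\begin{equation} \label{eqn:norm}
\|x\|^2:=\sum_{\alpha,\beta}x_\alpha x_\beta\left(r(\alpha,\beta)-\frac{(k(\alpha)-1)(k(\beta)-1)}{n-1}\right),
\end{equation}
where $r(\alpha,\beta)=\min\{k(\alpha),k(\beta)\}-1$ if $\alpha$ and $\beta$ are nested or equal, and $r(\alpha,\beta)=0$ otherwise. The boundary $\partial X$ of a CAT(0) space always carries the angular metric $\angle$.

\begin{thm} \label{thm:rigid}
Let $n\ge 4$ and let $X$ be a model of $G_n$.
\begin{enumerate}
\item After the metric of $X$ is rescaled, every multitwist $\prod T_\alpha^{a_\alpha}$ has translation length $\|\sum a_\alpha k(\alpha)\alpha\|$.
\item The angle in $\partial X$ between the attracting points of two nontrivial multitwists, commuting or not, is independent of $X$.
\item The diagonal link $L(\NC_n)$, with distances truncated at $\pi$, embeds isometrically in $\partial X$.
\end{enumerate}
\end{thm}

The closest earlier work is that of Crisp and Paoluzzi \cite{CP}, who studied rigidity for four strands and models of minimal dimension. Playing translation vectors of twists against relations in their centralizers is an idea of Kapovich and Leeb \cite{KL} and of Bridson \cite{Bridson}. That such data can control the geometry at infinity was shown for graph manifolds by Croke and Kleiner \cite{CK}. Our main external tool is the description of asymptotic cones of mapping class groups by Behrstock, Dru\c{t}u and Sapir \cite{BDS}.

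Section 2 translates noncrossing chains into multicurves. Section 3 determines the translation lengths of multitwists. Section 4 contains the main step, an inequality comparing a model of $G_n$ with models attached to subsurfaces. The results above are deduced in Section 5.

\section{Noncrossing chains and multicurves}
\subsection{The cone of a poset}
For each maximal chain $\hat0=w_0<\cdots<w_N=\hat1$ of $P$, take a copy of the \emph{chamber} $\{u\in\R^N:u_1\ge\cdots\ge u_N\}$. Write its points as formal sums $\sum_{i=1}^N a_iw_i$, where $a_i=u_i-u_{i+1}$ and $u_{N+1}=0$. Identifying equal sums gives a length space $\hK(P)$. It splits as
\[
\hK(P)=K(P)\times\R,
\]
where the last coordinate is $\sqrt N$ times the mean of the $u_i$, and $K(P)$ is the Euclidean cone over $L(P)$. We abbreviate $K_n=K(\NC_n)$, and likewise $\hK_n$ and $L_n$. The next lemma collects standard facts (cf.\ \cite{BM}).

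\begin{lem} \label{lem:cones} We have the following.
\begin{enumerate}
\item $|P|$ is CAT(0) if and only if $K(P)$ is CAT(0), if and only if $L(P)$ is CAT(1).
\item $\hK(P\times Q)=\hK(P)\times\hK(Q)$.
\item Let $\hat0=w_0<\cdots<w_j=\hat1$ be any chain, and let $a_1,\dots,a_{j-1}>0$. Near $\sum a_iw_i$, the space $\hK(P)$ is isometric to $\prod_i\hK([w_{i-1},w_i])$.
\item A map between posets of rank $N$ that preserves order and rank induces a $1$-Lipschitz map between their cones.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Truncating coordinates to $[0,1]$ is a $1$-Lipschitz retraction of $\hK(P)$ onto $|P|$, and $\hK(P)$ is the tangent cone of $|P|$ at the midpoint of the edge $\hat0\hat1$. The second equivalence is \cite[II.3.14]{BH}. (ii) The shuffles of two maximal chains subdivide the product of their chambers. (iii) Near this point, the inequalities between coordinates belonging to different intervals are strict. (iv) Chambers are sent isometrically to chambers.
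\end{proof}

Let $I$ be an interval of $[k]$. For $u\in\NC_k$, form $u/I$ by merging the blocks that meet $I$ and shrinking $I$ to its least element. This partition is noncrossing. If $j$ blocks meet $I$, then $\rk(u|_I)=|I|-j$ and $\rk(u/I)=\rk(u)+j-|I|$. Hence the map
\begin{equation} \label{eqn:piI}
\pi_I:\NC_k\to\NC_{|I|}\times\NC_{k-|I|+1},\qquad u\mapsto(u|_I,\,u/I),
\end{equation}
preserves order and rank.

\begin{lem} \label{lem:minima}
Let $w\in\NC_n$ have $k$ blocks. Restriction to the minima of these blocks is a map $[w,\hat1]\to\NC_k$ that induces an isometric embedding $K([w,\hat1])\to K_k$.
\end{lem}

\begin{proof}
The restriction preserves order and rank. By Lemma \ref{lem:cones}(iv), it is enough to find a left inverse with the same properties. We use induction on $k$. If all blocks of $w$ are intervals, the restriction is an isomorphism.

Otherwise, among the blocks that are not intervals, let $B_0$ have the largest minimum. Let $B_1,\dots,B_j$ be the blocks in its first gap. They are intervals, and the minima of $B_0,\dots,B_j$ are consecutive among all minima, so they give an interval $I\subseteq[k]$. Let $w'$ be obtained from $w$ by merging $B_0,\dots,B_j$.

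These blocks surround one region of the Kreweras complement of $w$, and $[w,\hat1]$ is a direct product over all such regions. Thus $u\mapsto(u\wedge w',u\vee w')$ is an isomorphism from $[w,\hat1]$ to $[w,w']\times[w',\hat1]$, and $[w,w']\cong\NC_{|I|}$. After restriction to minima this isomorphism becomes $\pi_I$. Composing $\pi_I$ with the left inverse for $w'$ in the second factor gives the required map.
\end{proof}

\subsection{Heights of a weighted multicurve}
We give two descriptions of the norm (\ref{eqn:norm}). For a $k$-subset $S\subseteq[n]$, let $\tilde e_S\in\R^{\binom n2}\oplus\R^n$ have entry $\sqrt2/k$ at each pair in $S$, entry $(k-1)/k$ at each element of $S$, and zeros elsewhere. Then $\tilde e_S\cdot\tilde e_{S'}$ is $|S|-1$ if $S\subseteq S'$, and is $0$ if $S\cap S'=\emptyset$. If $\alpha$ encloses the set $S$, let $e_\alpha$ be the component of $\tilde e_S$ orthogonal to $\tilde e_{[n]}$. Then
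\begin{equation} \label{eqn:euclid}
\|x\|=\Big|\sum x_\alpha e_\alpha\Big|.
\end{equation}

Next, complete the support of $x$ to a pants decomposition of $D_n$. There are $n-1$ pairs of pants, and $\alpha$ encloses $k(\alpha)-1$ of them. Define the \emph{height} of a pair of pants to be the sum of the weights of the curves enclosing it. By (\ref{eqn:norm}), $\|x\|^2$ is the sum of the squared deviations of the heights from their mean.

Fix a multicurve $\mu$, possibly empty. A \emph{region} is a component $U$ of $D_n\setminus\mu$. It is a disc with $k_U\ge2$ holes, each a puncture or a disc bounded by a curve of $\mu$. We identify $U$ with $D_{k_U}$ by shrinking the holes to punctures, in any orientation-preserving way. Call $x$ \emph{compatible} with $\mu$ if no curve of $x$ crosses $\mu$. In that case, let $x_U$ be the weighted multicurve in $D_{k_U}$ formed by the curves of $x$ that lie in $U$ and do not belong to $\mu$.

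\begin{lem} \label{lem:variance}
To each curve $\alpha$ not crossing $\mu$ one can assign a Euclidean vector $E(\alpha)$, depending only on the set of punctures inside $\alpha$, such that $E(x):=\sum x_\alpha E(\alpha)$ satisfies
\[
\|x\|^2=|E(x)|^2+\sum_U\|x_U\|^2
\]
for every $x$ compatible with $\mu$.
\end{lem}

\begin{proof}
Use a pants decomposition containing $\mu$ and the support of $x$. Let $h_U$ be the mean height of the $k_U-1$ pairs of pants in $U$, and let $h$ be the overall mean. Put $E(x)=\big(\sqrt{k_U-1}\,(h_U-h)\big)_U$. This is linear in $x$, and the number of pairs of pants of $U$ inside $\alpha$ depends only on the punctures inside $\alpha$. On $U$, the heights of $x$ and $x_U$ differ by a constant. The identity is now the usual decomposition of a variance.
\end{proof}

\subsection{The map $f$}
For $B\subset[n]$ with $2\le|B|\le n-1$, let $\alpha(B)$ be the boundary of a small neighborhood of the convex hull of $B$. For $w\in\NC_n$, let $f(w)$ be the sum of the curves $\alpha(B)$ over the blocks of $w$ of these sizes. Extend $f$ linearly on each chamber. Since $f(\hat1)=0$, this defines a map from $K_n$ to weighted multicurves.

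The curves of a maximal chain form a pants decomposition, with one pair of pants for each merger of two blocks. Up to an additive constant, the height of the $i$th pair of pants in $f(x)$ is the coordinate $u_i$ of $x$. Hence $f$ is a linear isometry on each chamber of $K_n$.

\begin{exa} {\rm
For $n=4$, every curve has squared norm $2/3$. The chain $\hat0<12|3|4<123|4<\hat1$ gives the curves $\alpha(12)$ and $\alpha(123)$. Their inner product is $1/3$, so they make the angle $\pi/3$. The curves $\alpha(12)$ and $\alpha(34)$ make the angle $2\pi/3$, and $f(12|34)$ divides it into two chambers.}
\end{exa}

\begin{lem} \label{lem:local}
Let $\xi\in K_n$ be different from the apex, and let $\mu$ be the support of $f(\xi)$. Then $k_U<n$ for each region $U$. For suitable identifications of the regions, the following hold for all $x,y$ near $\xi$.
\begin{enumerate}
\item $f(x)$ is compatible with $\mu$, and $f(x)_U=f(x^U)$ for a point $x^U\in K_{k_U}$.
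\item $d(x,y)^2=|E(f(x))-E(f(y))|^2+\sum_U d(x^U,y^U)^2$.
\end{enumerate}
Moreover, if $K_k$ is CAT(0) for all $k<n$, then $K_n$ is CAT(0) near $\xi$.
\end{lem}

\begin{proof}
Since $\mu$ is nonempty, $k_U<n$. Let $\hat0=w_0<\cdots<w_j=\hat1$ be the chain of $\xi$, as in Lemma \ref{lem:cones}(iii). A region $U$ corresponds to a block $C$ of some $w_i$ that is not a block of $w_{i-1}$. Its holes are the blocks of $w_{i-1}|_C$. Let $P_U$ be the interval above $w_{i-1}|_C$ in the lattice of noncrossing partitions of $C$. By Lemma \ref{lem:cones}(ii) and (iii), $\hK_n$ is isometric near $\xi$ to
\[
\prod_U\big(K(P_U)\times\R\big).
\]
Each $P_U$ is a product of lattices $\NC_k$ with $k\le k_U$, which gives the last assertion.

In a chamber containing $\xi$, the coordinates of the factor $U$ are the heights of the pairs of pants in $U$. The factors $\R$, modulo a common translation of all heights, therefore record $E(f(x))$. Identify $U$ with $D_{k_U}$ by keeping only the least puncture in each hole. This sends $\alpha(B)$ to the curve around the convex hull of the remaining punctures of $B$. So (i) holds, with $x^U$ the image of the $K(P_U)$-component of $x$ under the embedding of Lemma \ref{lem:minima}. That embedding is isometric, which proves (ii).
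\end{proof}

\section{Translation lengths of Dehn twists}
\subsection{Centralizers}
We use the following facts about a model $X$ of a group $G$.
\begin{enumerate}
\item[(C1)] The centralizer of a finite set $F\subset G$ acts cocompactly on each nonempty convex set of the form $\{z: d(z,gz)\le R_g\text{ for all }g\in F\}$. Indeed, if a translate $hQ$ of a fixed compact set $Q$ meets this set, there are finitely many possibilities for the tuple $(h^{-1}gh)_{g\in F}$; cf.\ \cite{Ruane}.
\item[(C2)] If $g$ has infinite order, then $\Min(g)=Y\times\R$. The centralizer $C(g)$ preserves this splitting and translates $\R$, and $Y$ is a model of $C(g)/\langle g\rangle$ (by (C1) and \cite[II.6.8, II.6.10]{BH}).
\item[(C3)] A free abelian subgroup acts as a lattice of translations on a flat \cite[II.7.1]{BH}. We write $\langle g,h\rangle$ for the inner product of two translation vectors. It is invariant under simultaneous conjugation. By (C2), $h\mapsto\langle g,h\rangle$ extends to a homomorphism $C(g)\to\R$.
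\item[(C4)] The space $\partial X$ is CAT(1) \cite[II.9.13]{BH}. In particular, it has no closed local geodesic of length less than $2\pi$.
\end{enumerate}

\begin{lem} \label{lem:descent}
If $\Br_n$ has a model, so does $G_n$. If $n\ge4$ and $G_n$ has a model, so does $G_{n-1}$.
\end{lem}

\begin{proof}
For the first claim, apply (C2) to the boundary twist. For the second, apply it to the twist about a curve enclosing $n-1$ punctures, whose centralizer in $G_n$ is a copy of $\Br_{n-1}$.
\end{proof}

\begin{lem} \label{lem:cycle}
Let $X$ be a model of $G_4$. Let $\alpha_1,\dots,\alpha_r$, $r\ge3$, be distinct curves such that cyclically consecutive ones are disjoint, and let $\xi_i\in\partial X$ be the attracting point of $T_{\alpha_i}$. Then $\sum_i\angle(\xi_i,\xi_{i+1})\ge2\pi$.
\end{lem}

\begin{proof}
By (C3), each angle lies in $(0,\pi)$. Join consecutive points by geodesics. Write $\Min(T_{\alpha_i})=Y\times\R$. The group $C(T_{\alpha_i})/\langle T_{\alpha_i}\rangle$ is commensurable with the mapping class group of a four-punctured sphere. It is therefore virtually free, so $Y$ is Gromov hyperbolic and distinct points of $\partial Y$ make the angle $\pi$. The twists about $\alpha_{i-1}$ and $\alpha_{i+1}$ have no common nontrivial power in this group, so their attracting points in $\partial Y$ differ.

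The boundary of $Y\times\R$ is the spherical suspension of $\partial Y$, with $\xi_i$ as a pole, and it embeds isometrically in $\partial X$. Hence our loop is locally geodesic at $\xi_i$. Now apply (C4).
\end{proof}

\subsection{The length formula}

\begin{pro} \label{pro:length}
Let $n\ge3$. Every model of $G_n$ can be rescaled so that each multitwist $\prod T_\alpha^{a_\alpha}$ has translation length $\|\sum a_\alpha k(\alpha)\alpha\|$.
\end{pro}

\begin{proof}
For $n=3$ all twists are conjugate and no two curves are disjoint, so let $n\ge4$. Let $t,t'$ be the twists about two disjoint curves, each enclosing two punctures. Put
\[
p=\langle t,t\rangle,\qquad b=\langle t,t'\rangle,\qquad c_k=\langle t,T_\alpha\rangle,
\]
where $\alpha$ encloses $k$ punctures and surrounds the curve of $t$. Set $c_2=p$ and $c_n=0$, and define $q$ by $c_3=p+2q$. By conjugation invariance, these numbers do not depend on the chosen curves.

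In the abelianized pure mapping class group of a disc with holes, the lantern relation gives
\begin{equation} \label{eqn:lantern}
T_J=\sum_{i\in J}T_i+\sum_{\{i,j\}\subseteq J}(T_{ij}-T_i-T_j).
\end{equation}
Here $T_J$ is the twist about any curve enclosing the set $J$ of holes, and $T_i=0$ if $i$ is a puncture. Apply the homomorphisms of (C3) to (\ref{eqn:lantern}). For disjoint or equal curves with $k(\beta)=j$ and $k(\alpha)=k$, we get
\begin{equation} \label{eqn:gram}
\langle T_\beta,T_\alpha\rangle=
\begin{cases}
\binom j2c_k&\text{if $\beta$ lies inside $\alpha$ or $\beta=\alpha$;}\\[3pt]
\binom j2\binom k2b&\text{if they are not nested.}
\end{cases}
\end{equation}
Applying $\langle t,\cdot\rangle$, with the curve of $t$ treated as a hole, gives
\begin{equation} \label{eqn:ck}
c_k=p+2(k-2)q+\tbinom{k-2}2b\qquad(2\le k\le n).
\end{equation}
We claim that also
\begin{equation} \label{eqn:key}
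p-4q+3b=0.
\end{equation}

First let $n=4$. Let $\theta$ be the angle between the twists about two nested curves, and let $\theta'$ be the angle between $t$ and $t'$. A twist about three punctures has squared length $3c_3$. Thus $c_3>0$, the angle $\theta$ is acute, and $\cos^2\theta=c_3/(3p)$. From $c_4=0$ we get $b=p-2c_3$, that is,
\[
\sin(\theta'/2)=\sqrt3\cos\theta.
\]
Lemma \ref{lem:cycle} for the cycle $\alpha(12),\alpha(123),\alpha(23),\alpha(234),\alpha(34)$ gives $4\theta+\theta'\ge2\pi$. Hence $0<\pi-2\theta\le\theta'/2\le\pi/2$, so $\sin2\theta\le\sqrt3\cos\theta$ and $\theta\le\pi/3$.

Next join three punctures by three arcs forming a triangle around the fourth. The curves around one side, and those around the union of two sides, form a cycle of six curves in which consecutive curves are nested. Lemma \ref{lem:cycle} gives $6\theta\ge2\pi$. Therefore $\theta=\pi/3$, so $q=-p/8$ and $b=-p/2$, and (\ref{eqn:key}) holds.

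For $n>4$, pass to the model $Y$ of $G_{n-1}$ given by Lemma \ref{lem:descent}. The translation of the discarded factor $\R$ is a homomorphism on $\Br_{n-1}$, so it is proportional to the exponent sum. Thus passing to $Y$ subtracts a constant multiple of $\binom j2\binom k2$ from $\langle T_\beta,T_\alpha\rangle$. This lowers $p$, $q$ and $b$ by the same amount and leaves $p-4q+3b$ unchanged. So (\ref{eqn:key}) follows by induction.

The equations $c_n=0$ and (\ref{eqn:key}) determine $q$ and $b$ from $p$. Rescale so that $p=4-4/(n-1)$. The solution is then
\[
q=1-\frac4{n-1},\qquad b=-\frac4{n-1},\qquad c_k=2k\Big(1-\frac{k-1}{n-1}\Big).
\]
With these values, (\ref{eqn:gram}) is $jk$ times the coefficient of $x_\alpha x_\beta$ displayed in (\ref{eqn:norm}).
\end{proof}

We call a model \emph{normalized} if it has this scale. Fix a base point $o\in X$. For a weighted multicurve $x$ and a positive integer $m$, put
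\[
T_x^{(m)}=\prod_\alpha T_\alpha^{\lfloor mx_\alpha/k(\alpha)\rfloor}.
\]
In a normalized model, the points $T_x^{(m)}o$ stay at bounded distance from a geodesic ray of speed $\|x\|$. For $x\ne0$, denote its endpoint by $x^+$. By \cite[II.9.8]{BH}, the limit
\[
d_X(x,y):=\lim_{m\to\infty}\tfrac1m\,d\big(T_x^{(m)}o,T_y^{(m)}o\big)
\]
exists and satisfies
\begin{equation} \label{eqn:cosine}
d_X(x,y)^2=\|x\|^2+\|y\|^2-2\|x\|\,\|y\|\cos\angle(x^+,y^+).
\end{equation}
If $x$ and $y$ are supported on a common multicurve, then $d_X(x,y)=\|x-y\|$. Since $f$ is isometric on chambers,
\begin{equation} \label{eqn:lipschitz}
d_X(f(x),f(y))\le d(x,y)\qquad(x,y\in K_n).
\end{equation}

\subsection{Brady's complex}

\begin{pro} \label{pro:brady}
If $n\ge3$ and $K_n$ is CAT(0), then $G_n$ has a normalized model $M_n$ in which equality always holds in (\ref{eqn:lipschitz}).
\end{pro}

\begin{proof}
As in \cite{BKL,Brady01}, regard $w\in\NC_n$ as the braid that rotates each block by one step. The rotation of a block $B$ has $|B|$th power $T_{\alpha(B)}$, and the top element is $\delta=\sigma_1\cdots\sigma_{n-1}$. The universal cover $\widehat M$ of Brady's complex has vertex set $\Br_n$, and one orthoscheme $g,gw_1,\dots,gw_{n-1}$ for each braid $g$ and each maximal chain. It is CAT(0) by Theorem \ref{thm:BM}. It splits as $M_n\times\R$ along the edges labeled $\delta$, and $M_n$ is a model of $G_n$. The tangent cone of $M_n$ at the vertex $o=\langle\delta\rangle$ is $K_n$, with $w$ representing the edge from $o$ to $wo$; see \cite[Section 8]{BM} and \cite{DMW}.

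On the integer points of a chamber of $\hK_n$, define
\[
\iota\Big(\sum a_iw_i\Big)=w_1^{a_1}w_2^{a_2}\cdots w_{n-1}^{a_{n-1}}.
\]
Raising all coordinates $u_i$ by one multiplies the value on the right by $\delta$. Raising only $u_j$, within the chamber, multiplies it by the conjugate of the atom $w_{j-1}^{-1}w_j$ under $w_j^{a_j}\cdots w_{n-1}^{a_{n-1}}$. This is again an atom, because conjugation by $w$ permutes the atoms below $w$. Hence $\iota$ sends the standard triangulation of the chamber by orthoschemes to orthoschemes of $\widehat M$. It induces a $1$-Lipschitz map $\iota:K_n\to M_n$, which near the apex is the identification with the tangent cone. If all $a_i$ are divisible by $n!$, then $\iota(mx)=T_{f(x)}^{(m)}o$.

The edges from $o$ to $\sigma_1o$ and to $\sigma_1^{-1}o=\sigma_2\cdots\sigma_{n-1}o$ make the angle $\pi$. Indeed, the map (\ref{eqn:piI}) with $I=\{1,2\}$ sends these two partitions to $(\hat1,\hat0)$ and $(\hat0,\hat1)$, which are opposite vectors. So the edge path through the points $\sigma_1^jo$ is an axis, and $T_{\alpha(12)}=\sigma_1^2$ has translation length $2\|\alpha(12)\|$. By Proposition \ref{pro:length}, $M_n$ is normalized.

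Now let $x,y$ have coefficients divisible by $n!$. Displacement is at least translation length, so $d(o,\iota(mx))\ge m\|f(x)\|$. Thus $\iota$ sends the ray through $x$ to a geodesic ray, and the same holds for $y$. These rays leave $o$ at the angle that $x$ and $y$ make in $K_n$. The CAT(0) inequality gives $d(\iota(mx),\iota(my))\ge m\,d(x,y)$. This is the required equality for such $x,y$. The general case follows by homogeneity and continuity.
\end{proof}

\section{Geodesics between multitwists}
Throughout this section, $n\ge4$ and $X$ is a normalized model of $G_n$. Our goal is the following inequality. Regions with $k_U=2$ contain no curves and are omitted from the sum.

\begin{pro} \label{pro:compare}
Let $\mu$ be a multicurve. For each region $U$ with $k_U\ge3$, let $Y_U$ be any normalized model of $G_{k_U}$. If $x$ and $y$ are weighted multicurves compatible with $\mu$, then
\[
d_X(x,y)^2\ge|E(x)-E(y)|^2+\sum_U d_{Y_U}(x_U,y_U)^2.
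\]
\end{pro}

The idea is that a geodesic between two multitwists, seen at a large scale, does nothing but twist. The same twisting can then be carried out in the models $Y_U$.

\subsection{Coordinates on the asymptotic cone}
Fix a nonprincipal ultrafilter $\omega$, and let $X_\omega$ be the ultralimit of the pointed spaces $(X,\frac1md,o)$. It is a complete CAT(0) space. The group $G_n$ has finite index in the mapping class group of the sphere with $n+1$ punctures. Hence the orbit map gives a bi-Lipschitz identification of $X_\omega$ with an asymptotic cone of the marking complex \cite{MM}.

An \emph{$\omega$-subsurface} is a sequence $V=(V_m)$ of essential connected subsurfaces other than pairs of pants, taken up to equality $\omega$-almost everywhere. The whole surface is allowed. So are annuli, which we identify with their cores and call \emph{$\omega$-curves}. An ordinary curve is regarded as a constant sequence. Crossing, and the set of enclosed punctures, are defined $\omega$-almost everywhere. In particular, $k(\alpha)$ and $e_\alpha$ make sense for $\omega$-curves.

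Let $P(V)\subseteq X_\omega$ be the limit of the sets of markings that contain $\partial V_m$ among their base curves. Let $\M(V)$ be the limit of the rescaled marking complexes of the $V_m$. Subsurface projection gives a Lipschitz map $X_\omega\to\M(V)$. If $V$ is not annular, then $\M(V)$ is tree-graded, and collapsing its pieces gives a real tree $\T_V$. (For a four-holed sphere, one collapses the limits of twist orbits.) We write $\chi_V:X_\omega\to\T_V$ for the resulting map.

For an $\omega$-curve $\alpha$, put $\T_\alpha=\R$. Let $\chi_\alpha(z)$ be the $\omega$-limit of $k(\alpha)/m$ times the signed twisting of $z_m$ about $\alpha_m$, measured from the base marking. If $\beta$ crosses $\alpha$, define $\rho_\alpha(\beta)$ in the same way, with $\beta_m$ in place of $z_m$.

\begin{thm}[{Behrstock--Dru\c{t}u--Sapir \cite[Section 4]{BDS}; see also \cite{Behrstock,BehMin}}] \label{thm:BDS}
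The maps $\chi_V$ have the following properties.
\begin{enumerate}
\item There is a constant $C$ such that, for all $z,z'\in X_\omega$,
\[
C^{-1}d(z,z')\le\sum_V d\big(\chi_V(z),\chi_V(z')\big)\le C\,d(z,z').
\]
\item If the endpoints of a topological arc in $\M(V)$ have the same image in $\T_V$, then the whole arc has that image.
\item The map $\chi_V$ is locally constant outside $P(V)$.
\item Let $z\in P(\alpha)$ and $s\in\R$. The isometry of $X_\omega$ given by $\big(T_{\alpha_m}^{\lfloor ms/k(\alpha)\rfloor}\big)$ increases $\chi_\alpha(z)$ by $s$ and changes no other coordinate of $z$.
\end{enumerate}
\end{thm}

Part (i) is the distance formula of \cite{BDS}. We indicate how the other parts follow from the construction. Part (ii) holds in any tree-graded space, since an arc lies in the union of a geodesic with the same endpoints and the pieces that this geodesic traverses \cite{DS}. For (iii), use (i) to compare $z\notin P(V)$ with its projection to $P(V)$. One finds an $\omega$-subsurface $V'$, met essentially by $\partial V$, for which $\chi_{V'}(z)$ is not the point determined by $\partial V$. The description of the image of $(\chi_V,\chi_{V'})$ in \cite{BDS} then shows that $\chi_V$ is constant near $z$. In (iv), if $\alpha$ lies inside a nonannular $V$, both projections of the marking contain $\alpha_m$, so they lie in one piece. All remaining projections, other than that to $\alpha_m$, change by a bounded amount.

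We also need Behrstock's inequality \cite{Behrstock}. In the limit it says that, for crossing $\omega$-curves $\alpha,\beta$ and any $z\in X_\omega$,
\begin{equation} \label{eqn:behrstock}
\chi_\alpha(z)=\rho_\alpha(\beta)\quad\text{or}\quad\chi_\beta(z)=\rho_\beta(\alpha).
\end{equation}
Likewise, if $\eta$ crosses both, then
\begin{equation} \label{eqn:behrstock2}
\rho_\alpha(\eta)=\rho_\alpha(\beta)\quad\text{or}\quad\rho_\beta(\eta)=\rho_\beta(\alpha).
\end{equation}
Disjoint curves have nearby annular projections. Hence $\chi_\alpha=\rho_\alpha(\beta)$ on $P(\beta)$, and
\begin{equation} \label{eqn:disjoint}
\rho_\alpha(\beta)=\rho_\alpha(\beta')\quad\text{if $\beta,\beta'$ cross $\alpha$ but not each other.}
\end{equation}

\begin{lem} \label{lem:convex}
Each set $P(V)$ is convex in $X_\omega$. If $V$ is not annular, the fibers of $P(V)\to\M(V)$ are convex as well.
\end{lem}

\begin{proof}
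There are finitely many orbits of subsurfaces. So a point $z\in P(V)$ can be represented by $(g_mo)$ with $g_m^{-1}V_m=V_0$ independent of $m$. Let $C_1$ be the centralizer of the twists about $\partial V_0$. Then $P(V)$ is the limit of the sets $g_mC_1o$.

The markings containing $\partial V_0$ form a coarse product, with one factor for each complementary component and one for each boundary annulus \cite{BehMin}. Let $C_2$ be the centralizer of the finitely generated group generated by the twists about all curves in $V_0$ and $\partial V_0$. It is commensurable with the group of mapping classes supported outside $V_0$, boundary twists included. So the fiber through $z$ is the limit of the sets $g_mC_2o$.

By (C1), both $C_1o$ and $C_2o$ lie at finite Hausdorff distance from convex sets. An ultralimit of convex sets is convex.
\end{proof}

\subsection{Geodesics only twist}
For a weighted multicurve $x$, let $[x]\in X_\omega$ be the point $(T_x^{(m)}o)$, so that $d([x],[y])=d_X(x,y)$. The base point lies in $P(\alpha)$ for every ordinary curve $\alpha$, and twisting about $\alpha$ preserves $P(\beta)$ whenever $\beta$ does not cross $\alpha$. By Theorem \ref{thm:BDS}(iv), we have $\chi_\alpha([x])=x_\alpha$ for the curves of $x$, and every other coordinate of $[x]$ equals that of the base point.

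\begin{lem} \label{lem:twist}
Let $\gamma:[0,\ell]\to X_\omega$ be the unit speed geodesic from $[x]$ to $[y]$.
\begin{enumerate}
\item If $V$ is not annular, then $\chi_V\circ\gamma$ is constant.
\item Only countably many functions $\chi_\alpha\circ\gamma$ are nonconstant. For almost every $t$, their derivatives $v_\alpha(t)$ are supported on pairwise disjoint $\omega$-curves, and
\[
\sum_\alpha|v_\alpha(t)|\le C,\qquad \Big|\sum_\alpha v_\alpha(t)e_\alpha\Big|\le1.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\chi_V([x])=\chi_V([y])$. By Lemma \ref{lem:convex}, $I=\gamma^{-1}(P(V))$ is a closed interval or empty. By Theorem \ref{thm:BDS}(iii), $\chi_V\circ\gamma$ is locally constant outside $I$. We may therefore assume that $I$ is nonempty, and then $\chi_V\circ\gamma$ has equal values at its ends. By Lemma \ref{lem:convex} again, the point preimages of the projected path $I\to\M(V)$ are intervals. So this path is constant or traces an arc monotonically. Now apply Theorem \ref{thm:BDS}(ii).

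(ii) By Theorem \ref{thm:BDS}(i), only countably many coordinates differ between any two rational times. Moreover, $t\mapsto(\chi_\alpha(\gamma(t)))_\alpha$ is a $C$-Lipschitz path in $\ell^1$. Such a path is differentiable in norm almost everywhere. Let $t$ be a point of differentiability.

If $v_\alpha(t)\ne0$, then $\gamma(t)\in P(\alpha)$ by Theorem \ref{thm:BDS}(iii). Also, $\chi_\alpha\circ\gamma$ avoids any prescribed value on a punctured neighborhood of $t$. By (\ref{eqn:behrstock}), no two such $\omega$-curves cross, so there are finitely many of them. For $h>0$, let $\tau_h$ be the isometry given by the multitwists
\[
\prod_\alpha T_{\alpha_m}^{\lfloor mhv_\alpha(t)/k(\alpha)\rfloor}.
\]
Part (i) and Theorem \ref{thm:BDS}(i), (iv) give $d(\tau_h\gamma(t),\gamma(t+h))/h\to0$ as $h\to0$. Since displacement is at least translation length, Proposition \ref{pro:length} gives
\[
d(\gamma(t),\tau_h\gamma(t))\ge h\,\Big|\sum_\alpha v_\alpha(t)e_\alpha\Big|.
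\]
As $d(\gamma(t),\gamma(t+h))=h$, the last inequality in (ii) follows.
\end{proof}

\subsection{Transferring a geodesic}
For $\omega$-curves, write $\alpha\prec\beta$ if they cross and $\rho_\alpha(\beta)\ne0$. This is a form of the time order of Masur and Minsky \cite{MM}.

\begin{lem} \label{lem:order}
The relation $\prec$ is a strict partial order.
\end{lem}

\begin{proof}
It is irreflexive. Suppose $\alpha\prec\beta\prec\eta$. Applying (\ref{eqn:behrstock}) at the base point gives $\rho_\beta(\alpha)=0$, whereas $\rho_\beta(\eta)\ne0$. By (\ref{eqn:disjoint}), $\alpha$ and $\eta$ cross. By (\ref{eqn:behrstock2}), $\rho_\alpha(\eta)=\rho_\alpha(\beta)\ne0$.
\end{proof}

\noindent
\emph{Proof of Proposition \ref{pro:compare}.}
Let $\gamma$ be as in Lemma \ref{lem:twist}, and abbreviate $\chi_\alpha(t)=\chi_\alpha(\gamma(t))$. For $\beta\in\mu$, both ends of $\gamma$ lie in the convex set $P(\beta)$. Hence $\chi_\alpha(t)$ is constant whenever $\alpha$ crosses $\mu$. For almost every $t$, the sum $v(t)=\sum v_\alpha(t)\alpha$ is thus a weighted $\omega$-multicurve compatible with $\mu$. Lemmas \ref{lem:variance} and \ref{lem:twist} give
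\begin{equation} \label{eqn:speed}
|E(v(t))|^2+\sum_U\|v(t)_U\|^2\le1.
\end{equation}
The vectors $E(\alpha)$ range over a finite set, so termwise integration gives
\[
\int_0^\ell E(v(t))\,dt=E(y)-E(x).
\]
By (\ref{eqn:speed}) and Minkowski's inequality, it remains to prove, for each region $U$, that
\begin{equation} \label{eqn:region}
d_{Y_U}(x_U,y_U)\le\int_0^\ell\|v(t)_U\|\,dt.
\end{equation}

Fix $U$, and let $k'(\alpha)$ and $e'_\alpha$ denote $k(\alpha)$ and $e_\alpha$ computed in $D_{k_U}$. Given $\varepsilon>0$, choose a finite set $A$ of $\omega$-curves in $U$ that contains the curves of $x_U$ and $y_U$ and satisfies
\begin{equation} \label{eqn:tail}
\int_0^\ell\Big|\sum_{\alpha\in A}v_\alpha(t)e'_\alpha\Big|\,dt\le\int_0^\ell\|v(t)_U\|\,dt+\varepsilon.
\end{equation}
This is possible by (\ref{eqn:euclid}) and the bound $\sum|v_\alpha|\le C$. Evaluating the sequences at one suitable index, we obtain ordinary curves $\bar\alpha$ in $D_{k_U}$, for $\alpha\in A$, with the same crossings and the same enclosed holes. We take $\bar\alpha=\alpha$ when $\alpha$ is constant. Fix a linear extension of $\prec$ on $A$, and define
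\[
\Phi_m(t)=\prod_{\alpha\in A}T_{\bar\alpha}^{\lfloor m\chi_\alpha(t)/k'(\alpha)\rfloor}\in G_{k_U},
\]
with the factors in this order. Then $\Phi_m(0)=T_{x_U}^{(m)}$ and $\Phi_m(\ell)=T_{y_U}^{(m)}$.

Call two times $t,t'$ \emph{linked} if no two members of
\[
D=\{\alpha\in A:\chi_\alpha(t)\ne\chi_\alpha(t')\}
\]
cross. Each $t$ is linked to all nearby times. To see this, take crossing $\alpha,\beta\in A$. If $\chi_\alpha(t)\ne\rho_\alpha(\beta)$, then $\chi_\beta$ is constant near $t$ by (\ref{eqn:behrstock}), and similarly with the roles exchanged. If both equalities in (\ref{eqn:behrstock}) hold at $t$, one of them still holds at $t'$. In every case, $\alpha$ and $\beta$ do not both lie in $D$. By compactness, there is a subdivision $0=t_0<\cdots<t_r=\ell$ in which consecutive times are linked.

Let $t,t'$ be linked, let $\alpha\in D$, and let $\beta\in A$ cross $\alpha$. Then $\beta\notin D$. At one of the two times $\chi_\alpha\ne\rho_\alpha(\beta)$, so $\chi_\beta=\rho_\beta(\alpha)$ at both. Hence either the factor of $\beta$ is trivial in both products, or $\beta\prec\alpha$. In other words, $T_{\bar\alpha}$ commutes with all nontrivial factors to its right. Therefore
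\[
\Phi_m(t)^{-1}\Phi_m(t')=\prod_{\alpha\in D}T_{\bar\alpha}^{\lfloor m\chi_\alpha(t')/k'(\alpha)\rfloor-\lfloor m\chi_\alpha(t)/k'(\alpha)\rfloor}.
\]
This is a multitwist about a multicurve that does not depend on $m$. Since $Y_U$ is normalized, it moves the base point of $Y_U$ by
\[
m\,\Big|\sum_{\alpha\in A}\big(\chi_\alpha(t')-\chi_\alpha(t)\big)e'_\alpha\Big|+O(1).
\]
Sum over the subdivision, divide by $m$, and let $m\to\infty$. The triangle inequality shows that $d_{Y_U}(x_U,y_U)$ is at most the left side of (\ref{eqn:tail}). Letting $\varepsilon\to0$ proves (\ref{eqn:region}). \qed

\section{Curvature of the noncrossing lattice}
We now combine the local description of $K_n$ with Proposition \ref{pro:compare}.

\begin{pro} \label{pro:main}
If $n\ge3$ and $G_n$ has a model, then $K_n$ is CAT(0).
\end{pro}

\begin{proof}
We use induction on $n$. The cone $K_3$ is a tripod. Let $n\ge4$ and let $X$ be a normalized model of $G_n$. By Lemma \ref{lem:descent} and induction, $K_k$ is CAT(0) for all $k<n$. Proposition \ref{pro:brady} then provides the models $M_k$ for $3\le k<n$.

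Let $\xi\in K_n$ be different from the apex, and let $x,y$ be near $\xi$. Apply Proposition \ref{pro:compare} with $\mu$ the support of $f(\xi)$ and $Y_U=M_{k_U}$. By Lemma \ref{lem:local} and Proposition \ref{pro:brady},
\begin{align*}
d_X(f(x),f(y))^2
&\ge|E(f(x))-E(f(y))|^2+\sum_U d_{M_{k_U}}\big(f(x^U),f(y^U)\big)^2\\
&=|E(f(x))-E(f(y))|^2+\sum_U d(x^U,y^U)^2\\
&=d(x,y)^2.
\end{align*}
Together with (\ref{eqn:lipschitz}) and (\ref{eqn:cosine}), this shows that the map
\begin{equation} \label{eqn:embedding}
L_n\to\partial X,\qquad x\mapsto f(x)^+,
\end{equation}
is locally an isometric embedding.

By Lemma \ref{lem:local}, $K_n$ is locally CAT(0) away from its apex, so the finite spherical complex $L_n$ is locally CAT(1). If it were not CAT(1), it would contain an isometrically embedded circle of length less than $2\pi$ \cite[II.5.4]{BH}. The image of this circle under (\ref{eqn:embedding}) would be a closed local geodesic of the same length, contrary to (C4). Hence $L_n$ is CAT(1) and $K_n$ is CAT(0).
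\end{proof}

\noindent
\emph{Proof of Theorem \ref{thm:main}.}
If $\Br_n$ is a CAT(0) group, then $G_n$ has a model by Lemma \ref{lem:descent}. Proposition \ref{pro:main} and Lemma \ref{lem:cones}(i) show that $|\NC_n|$ is CAT(0). The other implication is Theorem \ref{thm:BM}. \qed

\medskip
\noindent
\emph{Proof of Theorem \ref{thm:rigid}.}
Part (i) is Proposition \ref{pro:length}. Let $X,X'$ be normalized models of $G_n$. Proposition \ref{pro:compare} with $\mu$ empty gives $d_X\ge d_{X'}$, and by symmetry $d_X=d_{X'}$. By (\ref{eqn:cosine}), this proves (ii). By Propositions \ref{pro:main} and \ref{pro:brady}, we may take $X'=M_n$. Then $d_X(f(x),f(y))=d(x,y)$ on all of $K_n$, so (\ref{eqn:embedding}) is the embedding required in (iii). \qed

\medskip
\noindent
\emph{Proof of Corollary \ref{cor:main}.}
Part (i) follows from Theorems \ref{thm:main} and \ref{thm:BM}. For (ii), the contractible complex $|\NC_n|$ is CAT(0) exactly when it is locally CAT(0). Elder and McCammond \cite{EM} gave an algorithm that tests the latter property for finite piecewise Euclidean complexes.

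For (iii), the Artin group of type $B_n$ is the finite index subgroup of $\Br_{n+1}$ that fixes the last puncture. So the first assertion follows from Theorem \ref{thm:BM}. This subgroup contains the whole centralizer of the twist about the first $n$ punctures. Hence, if it is CAT(0), the proof of Lemma \ref{lem:descent} gives a model of $G_n$. Now suppose that $|\NC_k|$ is not CAT(0). By Lemma \ref{lem:descent} and Proposition \ref{pro:main}, no $G_n$ with $n\ge k$ has a model. Thus neither $\Br_n$ nor the Artin group of type $B_n$ is CAT(0) for $n\ge k$. \qed

\section{Concluding Remarks}
We have not decided whether the Brady--McCammond conjecture is true. Theorem \ref{thm:main} shows that it cannot be avoided. Any construction of CAT(0) spaces for the braid groups would prove it, whatever the cells, metric or dimension. A single closed local geodesic of length less than $2\pi$ in one diagonal link would show that all but finitely many braid groups are not CAT(0).

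The proof of Proposition \ref{pro:length} uses braids that permute the punctures, in order to reduce the inner products of twists to three numbers. For pure braid groups there are many more unknowns. It would be interesting to know whether the conjecture is also equivalent to the statement that all pure braid groups are CAT(0).

\end{document}
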